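\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\inner}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\fH}{\mathfrak H}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}

\title[Optimal Hypercontractivity on CAT(0) Cube Complexes]{Optimal Hypercontractivity and Log--Sobolev Inequalities for Groups Acting on CAT(0) Cube Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

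\begin{document}

\begin{abstract}
An action of a discrete group $G$ on a CAT(0) cube complex defines a Poisson-like semigroup $(P_t)_{t\ge0}$ on the von Neumann algebra of $G$. If the action is free on the vertices, we show that $P_t$ contracts $L_p$ into $L_q$ for $1<p\le q<\infty$ and $t\ge\frac12\log\frac{q-1}{p-1}$. This time is optimal whenever the length function takes the value $1$. For an arbitrary action, we compute the Log--Sobolev constant from the vertex stabilizers up to an additive error of $2$, which characterizes hypercontractivity.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a discrete group, $\lambda$ its left regular representation, and $\cL(G)$ its von Neumann algebra with the canonical trace $\tau$. We write $L_p=L_p(\cL(G),\tau)$. Suppose that $G$ acts on a CAT(0) cube complex $X$, which may be infinite-dimensional and need not be locally finite. Let $d$ be the edge-path distance between vertices. Fix a vertex $o$ and put $\psi(g)=d(o,go)$. This function is conditionally negative \cite{NR}, so the formula
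\[
 P_tf=\sum_{g\in G}e^{-t\psi(g)}\hat f(g)\lambda(g),\qquad f=\sum_{g\in G}\hat f(g)\lambda(g),
\]
defines a semigroup of unital, completely positive, trace-preserving maps. We look for the least time $t_{p,q}$ from which on $\norm{P_tf}_q\le\norm f_p$ holds for all $f$. If $\psi(g)=1$ for some $g$, a second-order expansion at $f=1+\epsilon(\lambda(g)+\lambda(g)^*)$ gives
\begin{equation}\label{eq:lower}
 t_{p,q}\ge\tfrac12\log\big(\tfrac{q-1}{p-1}\big).
\end{equation}

Our main result says that this time suffices for every free action.

\begin{theorem}\label{thm:hyper}
Suppose that $G$ acts freely on the vertices of $X$, and let $1<p\le q<\infty$. Then
\[
 t\ge\frac12\log\Big(\frac{q-1}{p-1}\Big)\quad\Longrightarrow\quad\norm{P_tf}_q\le\norm f_p\ \text{ for all }f\in L_p.
\]
If $\psi$ takes the value $1$, the two conditions are equivalent.
\end{theorem}

The optimal time for word lengths has been studied one family of groups at a time.
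\begin{itemize}
\item $\mathbb Z_2$ and $\mathbb Z$: these are the two-point inequality of Bonami \cite{Bon} and Gross \cite{Gro}, and the theorem of Weissler \cite{Wei}.
\item $\mathbb Z_n$: the case $n=4$ is due to Beckner, Janson and Jerison \cite{BJJ}. Yao \cite{Yao1} settled all $n\ge4$ in 2026; see also \cite{FI,XZ1}.
\item Free products of copies of $\mathbb Z_2$: Junge, Palazuelos, Parcet, Perrin and Ricard \cite{JPPPR}, building on \cite{CL,Bia}.
\item Free groups: after the partial results of \cite{JPPPR,JPPP,RX}, Xie and Zhang \cite{XZ2} obtained all $p,q$ in 2026. Yao \cite{Yao2} then gave a variational proof.
\end{itemize}
Sharp inequalities for algebras graded by a group are studied in \cite{Yao3}. For general groups, \cite[Theorem B]{JPPP} gives hypercontractivity under a growth assumption on $\psi$, at a time that depends on the growth.

Free groups are the case of Theorem \ref{thm:hyper} in which $X$ is a tree. The theorem also gives the optimal time for the word length on the fundamental group of every nonpositively curved cube complex with one vertex. This class contains the right-angled Artin groups and the virtually simple lattices of Burger and Mozes \cite{BM}. Its first assertion applies further to torsion-free finitely presented $C'(1/6)$ groups \cite{Wis}, to closed hyperbolic $3$-manifold groups \cite{BW}, and to Thompson's group $F$ \cite{Far}. To our knowledge, no result at the time $\frac12\log\frac{q-1}{p-1}$ was available in this generality.

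By Gross's method \cite{Gro}, Theorem \ref{thm:hyper} follows from a Log--Sobolev inequality (LSI) with constant $2$. We prove such an inequality for every action, free or not. Put
\[
 \Ent(\rho)=\tau(\rho\log\rho)-\tau(\rho)\log\tau(\rho),\qquad \cE(f)=\sum_g\psi(g)\abs{\hat f(g)}^2.
\]
We say that $\mathrm{LSI}(C,B)$ holds if
\[
 \Ent(\abs f^2)\le C\,\cE(f)+B\norm f_2^2\qquad\text{for all }f\in L_2\text{ with }\cE(f)<\infty.
\]
Let $G_m$ be the stabilizer of a vertex $m$, and for $s\ge0$ set
\[
 B(s)=\sup_m\big\{\log\abs{G_m}-2s\,d(o,m)\big\}\in[0,\infty].
\]

\begin{theorem}\label{thm:lsi}
For every action of $G$ on $X$ and every $s\ge0$ with $B(s)<\infty$, the inequality $\mathrm{LSI}(2+s,B(s))$ holds. Conversely, $\mathrm{LSI}(C,B)$ forces $B\ge B(C)$. In particular, if the action is free on the vertices, then
\[
 \tau(\abs f^2\log\abs f^2)-\norm f_2^2\log\norm f_2^2\le2\sum_g\psi(g)\abs{\hat f(g)}^2.
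\]
\end{theorem}

Thus large vertex stabilizers are the only obstruction to hypercontractivity.

\begin{corollary}\label{cor:stab}
Let $\beta=\sup_m\frac{\log\abs{G_m}}{2d(o,m)}\in[0,\infty]$, where $0/0=0$, and let $1<p<q<\infty$.
\begin{enumerate}
\item The best constant $C$ in $\mathrm{LSI}(C,0)$ satisfies $\beta\le C\le\beta+2$.
\item We have $\beta\big(\frac1p-\frac1q\big)\le t_{p,q}\le\frac{\beta+2}4\log\frac{q-1}{p-1}$. So $(P_t)$ is hypercontractive if and only if $\beta<\infty$.
\item If $\abs{G_o}=\max_m\abs{G_m}<\infty$, then $\norm{P_t}_{L_p\to L_q}=\abs{G_o}^{1/p-1/q}$ for all $t\ge\frac12\log\frac{q-1}{p-1}$.
\end{enumerate}
\end{corollary}

The next consequence makes no reference to cube complexes.

\begin{corollary}\label{cor:word}
Let $G\ne\{e\}$ be a torsion-free group with a finite generating set for which all relations have even length. If the word length is conditionally negative, then its semigroup satisfies
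\[
 \norm{P_t}_{L_p\to L_q}\le1\quad\Longleftrightarrow\quad t\ge\frac12\log\Big(\frac{q-1}{p-1}\Big)
\]
for $1<p\le q<\infty$. This applies to the surface groups
$\inner{a_1,b_1,\dots,a_n,b_n\mid[a_1,b_1]\cdots[a_n,b_n]}$.
\end{corollary}

We study a near-minimizer $f$ of the Log--Sobolev functional and differentiate its Euler--Lagrange equation. This scheme goes back to Rothaus \cite{Rot1,Rot2} and Bakry--\'Emery \cite{BE}, and \cite{Yao2} is the closest variational work in the present setting. The use of walls to obtain a curvature identity is also known; compare \cite{CM,WZ,Wir}. The difficulty is that the gradient of $f$ lies in a bimodule on which $f$ acts in two ways. Minimality controls each action separately, whereas the chain rule produces a mean of the two that exceeds their geometric mean. The new ingredient is a \textbf{two-sided operator inequality}, which recovers a large enough mean from the two \textbf{one-sided} bounds. The geometry of $X$ supplies the one-sided bounds, provided that we minimize over all base vertices at once.

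\medskip
Section \ref{sec:prelim} collects the tools we need. Section \ref{sec:reduction} derives all the results above from two lemmas. The first, which constructs near-minimizers, is proved in Section \ref{sec:min}. The second is the two-sided inequality, proved in Section \ref{sec:two}.

\section{Preliminary results and definitions}\label{sec:prelim}
We use only the $1$-skeleton of $X$. The $1$-skeleta of CAT(0) cube complexes are exactly the median graphs \cite{Che}. These are the connected graphs in which any three vertices have a unique \emph{median}, a vertex lying on a geodesic between each two of them. Each hyperplane, or \emph{wall}, splits the vertices into two convex \emph{half-spaces}. If $\cW(x,y)$ is the set of walls separating $x$ from $y$, then $d(x,y)=\abs{\cW(x,y)}$; see \cite{Sag,Che}. Clearly $\cW(x,z)=\cW(x,y)\triangle\cW(y,z)$. We write $\cW$ for the set of walls, $\fH$ for the set of half-spaces, and $\hat H$ for the wall of $H\in\fH$.

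\begin{lemma}\label{lem:gate}
For every vertex $m$ and every wall $h$, there is a neighbor $m'$ of $m$ such that
$d(m',x)\le\abs{\cW(m,x)\triangle\{h\}}$ for all vertices $x$.
\end{lemma}
\begin{proof}
Let $H$ be the side of $h$ not containing $m$, and let $y\in H$ be nearest to $m$. For $x\in H$, the median of $m,y,x$ lies in $H$ by convexity. It also lies on a geodesic from $m$ to $y$, so it equals $y$. Hence $d(m,x)=d(m,y)+d(y,x)$. Let $m'$ follow $m$ on a geodesic to $y$. Then $d(m',x)\le d(m,x)-1$ for $x\in H$, and $d(m',x)\le d(m,x)+1$ for all other $x$.
\end{proof}

For vertices $m,m'$ and $u\in L_2$, define
\[
 \cE_{m',m}(u)=\sum_gd(m',gm)\abs{\hat u(g)}^2\in[0,\infty],\qquad\cE_m=\cE_{m,m}.
\]
Let $A_m$ be the multiplier $\lambda(g)\mapsto d(m,gm)\lambda(g)$, so that $\cE_m$ is its quadratic form and $\cE=\cE_o$.

\begin{lemma}\label{lem:kato}
For all $u\in L_2$ we have $\cE_m(\abs u)+\cE_{m'}(\abs{u^*})\le2\cE_{m',m}(u)$.
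\end{lemma}
\begin{proof}
Put $m_1=m'$ and $m_2=m$. The kernel $e^{-td}$ is positive definite on the vertices. So the Schur multiplier by $((i,g),(j,k))\mapsto e^{-td(g^{-1}m_i,k^{-1}m_j)}$ is completely positive. On $M_2(\cL(G))$ it acts by
\[
 T_t(e_{ij}\otimes\lambda(g))=e^{-td(m_i,gm_j)}e_{ij}\otimes\lambda(g),
\]
and it extends to a positivity-preserving self-adjoint contraction on the corresponding $L_2$-space. For self-adjoint $Y$ we have
\[
 \inner{\abs Y,T_t\abs Y}-\inner{Y,T_tY}=4\inner{Y_+,T_tY_-}\ge0.
\]
Hence $\inner{\abs Y,(1-T_t)\abs Y}\le\inner{Y,(1-T_t)Y}$. Take $Y=\left(\begin{smallmatrix}0&u\\u^*&0\end{smallmatrix}\right)$, for which $\abs Y=\operatorname{diag}(\abs{u^*},\abs u)$. Divide by $t$ and let $t\downarrow0$.
\end{proof}

We now fix a vertex $m$ and describe the gradient of $\cE_m$. Let $\cK=\ell_2(\fH\times G)$, with the commuting left and right actions
\[
 L_{\lambda(g)}\delta_{(H,k)}=\delta_{(gH,gk)},\qquad R_{\lambda(g)}\delta_{(H,k)}=\delta_{(H,kg)}.
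\]
Both actions are free on $\fH\times G$, so they extend to normal actions of $\cL(G)$. Define a closed operator $\partial$ from $L_2$ to $\cK$, and a multiplication operator $D\ge0$ on $\cK$, by
\[
 (\partial u)(H,k)=\frac{\mathbf 1_H(km)-\mathbf 1_H(m)}{\sqrt2}\,\hat u(k),\qquad D(H,k)=\abs{\cW(m,km)\triangle\{\hat H\}}.
\]
We allow $\inner{\xi,D\xi}=\infty$. On the support of $\partial u$ the wall $\hat H$ separates $m$ from $km$, so $D(H,k)=d(m,km)-1$ there. Consequently
\begin{equation}\label{eq:bochner}
 \norm{\partial u}^2=\cE_m(u),\qquad\inner{\partial u,D\,\partial u}=\norm{A_mu}_2^2-\cE_m(u),\qquad u\in\Dom A_m.
\end{equation}
The antiunitary involution $\Theta\delta_{(H,k)}=\delta_{(k^{-1}H,k^{-1})}$ satisfies
\begin{equation}\label{eq:flip}
 \Theta D\Theta=D,\qquad\Theta L_u\Theta=R_{u^*}.
\end{equation}

Let $f\in L_2^+$ have spectral measure $E$. A bounded Borel function of $(a,b)\in[0,\infty)^2$ acts on $\cK$ through the joint spectral measure $L_{E(\mathrm da)}R_{E(\mathrm db)}$. For $\xi\in\cK$ we write
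\[
 \nu_\xi(\mathrm da,\mathrm db)=\inner{\xi,L_{E(\mathrm da)}R_{E(\mathrm db)}\xi}.
\]
The following chain rule is standard \cite{DL,CS}. We include the proof because $f$ may be unbounded.

\begin{lemma}\label{lem:chain}
Let $f\in L_2^+$ with $\cE_m(f)<\infty$, and let $\phi\in C^1([0,\infty))$ have a bounded derivative. Then $\partial\phi(f)=\phi^{[1]}(L_f,R_f)\partial f$, where $\phi^{[1]}(a,b)=\frac{\phi(a)-\phi(b)}{a-b}$ and $\phi^{[1]}(a,a)=\phi'(a)$.
\end{lemma}
\begin{proof}
We have
\[
 \mathbf 1_H(glm)-\mathbf 1_H(m)=\big(\mathbf 1_{g^{-1}H}(lm)-\mathbf 1_{g^{-1}H}(m)\big)+\big(\mathbf 1_H(gm)-\mathbf 1_H(m)\big).
\]
Comparing coefficients gives $\partial(uu')=L_u\partial u'+R_{u'}\partial u$ for bounded $u,u'\in\Dom\partial$. This proves the formula for bounded $f$ and polynomial $\phi$. Approximation in $C^1$ and closedness of $\partial$ give it for bounded $f$ and every $\phi$.

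In general, let $f_n=\min(f,n)$. The measure $\pi_t(\mathrm da,\mathrm db)=\tau(E(\mathrm da)e^{-tA_m}E(\mathrm db))$ is positive, and for Lipschitz $\theta$,
\[
 \inner{\theta(f),(1-e^{-tA_m})\theta(f)}=\tfrac12\int(\theta(a)-\theta(b))^2\dd\pi_t .
\]
Therefore $\cE_m(f_n)\le\cE_m(f)$. Since $f_n\to f$ in $L_2$, the vectors $\partial f_n$ converge to $\partial f$ weakly, hence in norm. Also $\phi^{[1]}(a\wedge n,b\wedge n)\to\phi^{[1]}(a,b)$ pointwise and boundedly. Closedness of $\partial$ finishes the proof.
\end{proof}

Finally, we recall the tracial version of Gross's theorem \cite{Gro,OZ}.

\begin{lemma}\label{lem:gross}
If $\mathrm{LSI}(C,B)$ holds with $C>0$, then $\norm{P_t}_{L_p\to L_q}\le e^{B(1/p-1/q)}$ whenever $1<p\le q<\infty$ and $t\ge\frac C4\log\frac{q-1}{p-1}$.
\end{lemma}
\begin{proof}
Let $u\in\cL(G)$ be positive and invertible. Put $u_t=P_tu$ and $q=q(t)=1+(p-1)e^{4t/C}$. For $t>0$,
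\[
 \frac{\mathrm d}{\mathrm dt}\log\norm{u_t}_{q}=\frac1{\tau(u_t^q)}\Big(\frac{\dot q}{q^2}\Ent(u_t^q)-\inner{A_ou_t,u_t^{q-1}}\Big).
\]
Lemma \ref{lem:chain} and the inequality $(a-b)(a^{q-1}-b^{q-1})\ge\frac{4(q-1)}{q^2}(a^{q/2}-b^{q/2})^2$ give $\inner{A_ou_t,u_t^{q-1}}\ge\frac{4(q-1)}{q^2}\cE(u_t^{q/2})$. So the derivative is at most $B\dot q/q^2$. Integration, approximation and the $L_q$-contractivity of $P_t$ prove the claim for positive $u$.

For general $u$, apply $P_t$ to the positive matrix $\left(\begin{smallmatrix}\abs{u^*}&u\\u^*&\abs u\end{smallmatrix}\right)$. This gives $P_tu=(P_t\abs{u^*})^{1/2}c\,(P_t\abs u)^{1/2}$ with $\norm c\le1$, and H\"older's inequality applies.
\end{proof}

\section{Reduction to a two-sided operator inequality}\label{sec:reduction}
Fix $s\ge0$, $0<\alpha<\frac2{2+s}$ and $N\ge1$. We replace the logarithm by the bounded function
\[
 v(a)=N\tanh\Big(\frac{\log a}N\Big),\qquad v(0)=-N,
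\]
which satisfies $\abs v\le N$ and $0\le av'(a)\le1$. Put $\Phi(\rho)=2\int_1^\rho v(\sqrt\theta)\dd\theta$. This function is convex and nonnegative, and it increases to $\rho\log\rho-\rho+1$ as $N\to\infty$.

For $f\in L_2^+$ and $u\in L_2$, Klein's inequality reads
\begin{equation}\label{Eq:klein}
 \tau\Phi(u^*u)\ge\tau\Phi(f^2)+2\tau\big(v(f)(u^*u-f^2)\big).
\end{equation}
It follows by integrating the tangent-line inequality for $\Phi$ against the positive measure $\tau(E_{f^2}(\mathrm da)E_{u^*u}(\mathrm db))$. Applying it in both directions, we get for $f,u\in L_2^+$ of norm at most $1$
\begin{equation}\label{eq:cont}
 \abs{\tau\Phi(u^2)-\tau\Phi(f^2)}\le2N\norm{u^2-f^2}_1\le4N\norm{u-f}_2.
\end{equation}

Let $\mathbb S_+=\{f\in L_2^+:\norm f_2=1\}$ and $\varrho(m)=d(m,Go)$. Define
\[
 J_m(f)=\cE_m(f)+\alpha s\,\varrho(m)-\frac\alpha2\tau\Phi(f^2),\qquad J_*=\inf_m\inf_{f\in\mathbb S_+}J_m(f).
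\]
Since $0\le\tau\Phi(f^2)\le4N$ on $\mathbb S_+$ and $J_o(1)=0$, we have $-2N\le J_*\le0$. The infimum need not be attained, and the first lemma provides a substitute.

\begin{lemma}\label{lem:min}
For every $0<\epsilon<1$ there are a vertex $m$, elements $f\in\mathbb S_+\cap\Dom A_m$ and $j\in L_2^+$, and a real number $\mu$ with $\abs\mu\le3N+7$, with the following properties. Here $w=\alpha v+\mu$ and $\kappa=\frac{\alpha s}2+7\epsilon$.
\begin{enumerate}
\item $J_m(f)\le J_*+7\epsilon$.
\item $A_mf=w(f)f+j$ and $\norm j_2\le3\epsilon$. Moreover $f\ge c$ for some constant $c>0$.
\item For every neighbor $m'$ of $m$ and every $u\in L_2$,
\[
 \cE_{m',m}(u)\ge\tau(w(f)u^*u)-\kappa\norm u_2^2.
\]
\end{enumerate}
\end{lemma}

The second lemma is the heart of the paper. Averaging the two bounds in \eqref{eq:one} below would give only $\frac12(w(a)+w(b))$ in \eqref{eq:two}, which is too small for our purpose.

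\begin{lemma}\label{lem:two}
Let $m$ be a vertex, $w$ a bounded continuous real function on $[0,\infty)$, and $\kappa\ge0$. Let $f\in\Dom A_m$ satisfy $f\ge c>0$ and $A_mf\ge w(f)f$. Suppose that for all $\xi\in\cK$,
\begin{equation}\label{eq:one}
 \inner{\xi,D\xi}+\kappa\norm\xi^2\ge\max\big\{\inner{\xi,L_{w(f)}\xi},\inner{\xi,R_{w(f)}\xi}\big\}.
\end{equation}
Then for all $\xi\in\cK$,
\begin{equation}\label{eq:two}
 \inner{\xi,D\xi}+\kappa\norm\xi^2\ge\int\frac{aw(a)+bw(b)}{a+b}\dd\nu_\xi(a,b).
\end{equation}
\end{lemma}

These lemmas are proved in Sections \ref{sec:min} and \ref{sec:two}. Together they force a near-minimizer to have almost no energy.

\begin{proposition}\label{prop:energy}
The pair $(m,f)$ of Lemma \ref{lem:min} satisfies
\[
 \Big(1-\alpha-\frac{\alpha s}2-7\epsilon\Big)\cE_m(f)\le3(4N+10)\epsilon.
\]
\end{proposition}
\begin{proof}
We first verify \eqref{eq:one}. For $\xi\in\cK$ and $H\in\fH$, let $\xi_H=\sum_k\xi(H,k)\lambda(k)\in L_2$. Lemma \ref{lem:gate} gives a neighbor $m'$ of $m$, depending on $H$, with $D(H,k)\ge d(m',km)$ for all $k$. By Lemma \ref{lem:min}(3),
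\[
 \sum_kD(H,k)\abs{\xi(H,k)}^2\ge\cE_{m',m}(\xi_H)\ge\tau(w(f)\xi_H^*\xi_H)-\kappa\norm{\xi_H}_2^2.
\]
Summing over $H$ gives the bound for $R_{w(f)}$. The bound for $L_{w(f)}$ follows from \eqref{eq:flip}. Since $j\ge0$, Lemma \ref{lem:two} applies.

Let $\phi(a)=aw(a)$ and $\nu=\nu_{\partial f}$, a measure of total mass $\cE_m(f)$. From \eqref{eq:bochner} and \eqref{eq:two} we obtain
\[
 \norm{A_mf}_2^2\ge(1-\kappa)\cE_m(f)+\int\frac{\phi(a)+\phi(b)}{a+b}\dd\nu.
\]
On the other hand, the equation for $f$ and Lemma \ref{lem:chain} give
\[
 \norm{A_mf}_2^2=\inner{\partial f,\partial\phi(f)}+\inner{A_mf,j}=\int\phi^{[1]}\dd\nu+\inner{A_mf,j}.
\]
For $a>b>0$ and $\theta=\log(a/b)$ we have $w(a)-w(b)\le\alpha\theta$, and therefore
\[
 \phi^{[1]}(a,b)-\frac{\phi(a)+\phi(b)}{a+b}=\frac{2ab\,(w(a)-w(b))}{a^2-b^2}\le\alpha\,\frac\theta{\sinh\theta}\le\alpha.
\]
By symmetry and continuity, the bound $\alpha$ holds for all $a,b>0$. Hence $(1-\kappa-\alpha)\cE_m(f)\le\inner{A_mf,j}$. It remains to note that $\norm{A_mf}_2\le\norm w_\infty+\norm j_2\le4N+10$.
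\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lsi}]
Assume $B(s)<\infty$, so that all stabilizers are finite. We claim that
\begin{equation}\label{eq:claim}
 J_*\ge-\frac\alpha2B(s).
\end{equation}
Take $(m,f)$ from Lemma \ref{lem:min} and let $\epsilon\to0$, with $s,\alpha,N$ fixed. Since $\alpha+\alpha s/2<1$, Proposition \ref{prop:energy} gives $\cE_m(f)\to0$.

Let $f_0\ge0$ be the conditional expectation of $f$ onto $\cL(G_m)$. As $d(m,gm)\ge1$ for $g\notin G_m$,
\[
 1-\norm{f_0}_2^2=\norm{f-f_0}_2^2\le\cE_m(f).
\]
The Cauchy--Schwarz inequality for the coefficients of $f_0$ gives $\norm{f_0}_\infty^2\le\abs{G_m}$. Thus
\[
 \tau\Phi(f_0^2)\le\tau(f_0^2\log f_0^2)+1-\norm{f_0}_2^2\le\log\abs{G_m}+\cE_m(f).
\]
By \eqref{eq:cont}, $\tau\Phi(f^2)\le\log\abs{G_m}+o(1)$, where the error is bounded in terms of $\cE_m(f)$ and $N$ only. The order of $G_m$ is constant on the orbit of $m$, so $\log\abs{G_m}-2s\varrho(m)\le B(s)$. We conclude that
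\[
 J_*+7\epsilon\ge J_m(f)\ge-\frac\alpha2\big(\log\abs{G_m}-2s\varrho(m)\big)-o(1)\ge-\frac\alpha2B(s)-o(1),
\]
which proves \eqref{eq:claim}.

At the vertex $o$, \eqref{eq:claim} says that $\tau\Phi(f^2)\le\frac2\alpha\cE(f)+B(s)$ for all $f\in\mathbb S_+$. Let $N\to\infty$ and $\alpha\uparrow\frac2{2+s}$. By monotone convergence and homogeneity, $\mathrm{LSI}(2+s,B(s))$ holds for positive $f$. For general $f$, the operators $\abs f$ and $\abs{f^*}$ have the same distribution. We average the inequalities for these two and use Lemma \ref{lem:kato} with $m=m'=o$.

For the converse, note that $\psi\le2d(o,m)$ on $G_m$. If $Q\in\cL(G_m)$ is a nonzero projection, then $\mathrm{LSI}(C,B)$ applied to $Q$ gives
\[
 \log\frac1{\tau(Q)}\le2C\,d(o,m)+B.
\]
If $G_m$ is finite, the projection $Q=\abs{G_m}^{-1}\sum_{g\in G_m}\lambda(g)$ has trace $\abs{G_m}^{-1}$. If $G_m$ is infinite, $\cL(G_m)$ is infinite-dimensional and contains nonzero projections of arbitrarily small trace. In both cases $B\ge\log\abs{G_m}-2C\,d(o,m)$.
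\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyper}]
For a free action $B(0)=0$. Apply Theorem \ref{thm:lsi} and Lemma \ref{lem:gross}. The last assertion is \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
We have $B(s)=0$ if and only if $s\ge\beta$. So Theorem \ref{thm:lsi} gives (1), and Lemma \ref{lem:gross} gives the upper bound in (2). Suppose that $\norm{P_t}_{L_p\to L_q}\le1$. For a projection $Q\in\cL(G_m)$, H\"older's inequality yields
\[
 e^{-2td(o,m)}\tau(Q)\le\tau(Q\,P_tQ)\le\tau(Q)^{1+1/p-1/q}.
\]
With $Q$ as in the preceding converse, we get $t\ge\beta(\frac1p-\frac1q)$.

In (3) we have $B(0)=\log\abs{G_o}$, which gives the upper bound. It is attained at the projection $\abs{G_o}^{-1}\sum_{g\in G_o}\lambda(g)$, which is fixed by $P_t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:word}]
The Cayley graph is bipartite. We recall why it embeds isometrically in a cube, a fact due to Roth and Winkler \cite{RW}. Let $d_G$ be the word metric. By Schoenberg's theorem there is a map $\iota$ from $G$ to a real Hilbert space with $\norm{\iota(g)-\iota(k)}^2=d_G(g,k)$. For an oriented edge $(g,k)$, put $H_{g,k}=\{l:d_G(l,k)<d_G(l,g)\}$. Since the graph is bipartite,
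\[
 \inner{\iota(k)-\iota(g),\iota(l)-\iota(g)}=\tfrac12\big(1+d_G(g,l)-d_G(k,l)\big)=\mathbf 1_{H_{g,k}}(l).
\]
So the unit vectors $\iota(k)-\iota(g)$ have inner products in $\{0,\pm1\}$. Up to sign they form an orthonormal family, whose members correspond bijectively to the partitions $\{H_{g,k},H_{k,g}\}$. By Parseval's identity, $d_G(l,l')$ is the number of these partitions that separate $l$ from $l'$.

Let $o$ be the choice, from each partition, of the part containing $e$. Consider all choices of parts that differ from $o$ in finitely many partitions, and join two choices if they differ in exactly one. This is a hypercube, hence a median graph. The group $G$ acts on it, and $d(o,go)=d_G(e,g)$. Each stabilizer $G_m$ lies in the ball of radius $2d(o,m)$. So it is finite, and hence trivial. Theorem \ref{thm:hyper} now applies.

A surface group is torsion-free, and its relator has even length. For $n=1$ the group is $\mathbb Z^2$. For $n\ge2$, the Cayley graph is dual to the tiling of the hyperbolic plane by regular $4n$-gons with angles $\pi/(2n)$. The same graph is the Cayley graph of the Coxeter group generated by the reflections in the sides of a tile. Its metric is therefore conditionally negative by \cite{BJS}.
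\end{proof}

\section{Proof of Lemma \ref{lem:min}}\label{sec:min}
We use the variational principle of Borwein and Preiss \cite{BP}. Its short proof is repeated here, since we need the perturbation to be positive.

\begin{lemma}\label{lem:bp}
Let $J:\mathbb S_+\to\mathbb R\cup\{\infty\}$ be lower semicontinuous, bounded below, and not identically infinite. For every $\epsilon>0$ there is $j\in L_2$ with $j\ge\epsilon$ and $\norm j_2\le3\epsilon$ such that $u\mapsto J(u)-2\tau(ju)$ attains its minimum on $\mathbb S_+$.
\end{lemma}
\begin{proof}
Put $J^0(u)=J(u)+\epsilon\norm{u-1}_2^2$. Inductively choose $f_n\in\mathbb S_+$ with $J^n(f_n)\le\inf J^n+\epsilon8^{-n}$, and put
\[
 J^{n+1}(u)=J^n(u)+\epsilon2^{-n}\norm{u-f_n}_2^2.
\]
Then
\[
 J^{n+1}(f_{n+1})\le J^n(f_n)+\epsilon8^{-n-1}\le J^n(f_{n+1})+2\epsilon8^{-n}.
\]
Hence $\norm{f_{n+1}-f_n}_2^2\le2\cdot4^{-n}$, and $f_n$ converges to some $f\in\mathbb S_+$.

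Let $J^\infty=\sup_nJ^n$. For $k\le n$ we have $J^k(f_n)\le\inf J^\infty+\epsilon8^{-n}$. Letting $n\to\infty$ and then $k\to\infty$ shows that $f$ minimizes $J^\infty$. On $\mathbb S_+$, the function $J^\infty(u)$ differs by a constant from $J(u)-2\tau(ju)$, where $j=\epsilon(1+\sum_{n\ge0}2^{-n}f_n)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:min}]
Choose $m$ with $\inf J_m\le J_*+\epsilon$. The functional $J_m$ is lower semicontinuous by Fatou's lemma and \eqref{eq:cont}. Let $j$ and a minimizer $f$ be given by Lemma \ref{lem:bp}. Since $0\le\tau(ju)\le3\epsilon$ on $\mathbb S_+$, property (1) holds. In particular $\cE_m(f)\le2N+7$.

\smallskip\noindent\textbf{Property (2).}
Let $u$ be any self-adjoint unit vector. By Lemma \ref{lem:kato}, $\cE_m(\abs u)\le\cE_m(u)$, and also $\tau(j\abs u)\ge\tau(ju)$. Thus $f$ minimizes
\[
 \cE_m(u)-\frac\alpha2\tau\Phi(u^2)-2\tau(ju)
\]
over all self-adjoint unit vectors. Inequality \eqref{Eq:klein} is an equality at $u=f$. So $f$ also minimizes the quadratic expression
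\[
 \cE_m(u)-\alpha\tau(v(f)u^2)-2\tau(ju)
\]
over the same set. The Lagrange multiplier rule gives $A_mf=\alpha v(f)f+\mu f+j$ in the sense of forms. The right-hand side lies in $L_2$, so $f\in\Dom A_m$. Pairing with $f$ yields
\begin{equation}\label{eq:mu}
 \mu=\cE_m(f)-\alpha\tau(v(f)f^2)-\tau(jf),
\end{equation}
and hence $\abs\mu\le3N+7$.

For $K>\norm w_\infty$ we have $(A_m+K)f\ge j\ge\epsilon$. The resolvent $(A_m+K)^{-1}$ preserves positivity, so $f\ge\epsilon/K$.

\smallskip\noindent\textbf{Property (3).}
We may assume $\norm u_2=1$. The operators $\abs u$ and $\abs{u^*}$ have the same distribution, and $\varrho(m')\le\varrho(m)+1$. By Lemma \ref{lem:kato} and property (1),
\[
 \cE_{m',m}(u)+\alpha s\Big(\varrho(m)+\frac12\Big)-\frac\alpha2\tau\Phi(u^*u)\ge\frac{J_m(\abs u)+J_{m'}(\abs{u^*})}2\ge J_*\ge J_m(f)-7\epsilon.
\]
We rearrange this and use \eqref{Eq:klein} and \eqref{eq:mu}:
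\[
\begin{split}
 \cE_{m',m}(u)+\kappa&\ge\cE_m(f)+\frac\alpha2\big(\tau\Phi(u^*u)-\tau\Phi(f^2)\big)\\
 &\ge\cE_m(f)-\alpha\tau(v(f)f^2)+\alpha\tau(v(f)u^*u)\\
 &\ge\mu+\alpha\tau(v(f)u^*u)=\tau(w(f)u^*u).\qedhere
\end{split}
\]
\end{proof}

\section{Proof of Lemma \ref{lem:two}}\label{sec:two}
In this section the vertex $m$ is fixed, and we write $A=A_m$ and $P_t=e^{-t A}$. The idea is to split $\xi=L_f\zeta+R_f\zeta$ and apply one of the bounds in \eqref{eq:one} to each summand. The cross term is controlled by the next lemma, a noncommutative form of the classical ground-state inequality.

\begin{lemma}\label{lem:picone}
For every positive $F\in\cL(G)$, every $\zeta\in\cK$ and every $t>0$,
\[
 2\re\inner{L_F\zeta,e^{-tD}R_F\zeta}\le\inner{\zeta,(L_FR_{P_tF}+L_{P_tF}R_F)\zeta}.
\]
\end{lemma}
\begin{proof}
Let $(\omega_h)_{h\in\cW}$ be independent random signs of mean $e^{-t}$ on the product space $\Omega=\{\pm1\}^{\cW}$. For finite $Z\subset\cW$ put $\chi_Z=\prod_{h\in Z}\omega_h$. Then $\chi_Z\chi_{Z'}=\chi_{Z\triangle Z'}$ and $\mathbb E\chi_Z=e^{-t\abs Z}$. The group $G$ acts unitarily on $L_2(\Omega)$, with $g\chi_Z=\chi_{gZ}$.

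On $\widetilde\cK=L_2(\Omega)\otimes\cK$ define
\[
 \widetilde L_{\lambda(g)}=g\otimes L_{\lambda(g)},\qquad\widetilde R_{\lambda(g)}=1\otimes R_{\lambda(g)}.
\]
By Fell's absorption principle, these extend to normal actions of $\cL(G)$. Identify $\cK$ with $1\otimes\cK$, and let $\Pi$ be the orthogonal projection onto it. Then $\Pi$ commutes with both actions, and they restrict to $L$ and $R$.

Define a self-adjoint unitary $U$ on $\widetilde\cK$ by
\[
 U(\varphi\otimes\delta_{(H,k)})=\chi_{\cW(m,km)\triangle\{\hat H\}}\,\varphi\otimes\delta_{(H,k)}.
\]
Then $\Pi U\Pi=e^{-tD}$ on $\cK$. Put $L'_u=U\widetilde L_uU$ and $R'_u=U\widetilde R_uU$. A direct computation gives
\[
\begin{split}
 L'_{\lambda(g)}(\varphi\otimes\delta_{(H,k)})&=\chi_{\cW(m,gm)}\,(g\varphi)\otimes\delta_{(gH,gk)},\\
 R'_{\lambda(l)}(\varphi\otimes\delta_{(H,k)})&=\chi_{\cW(km,klm)}\,\varphi\otimes\delta_{(H,kl)}.
\end{split}
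\]
The second formula shows that $R'$ commutes with $\widetilde L$. Taking expectations in both formulas and using normality, we find on $\cK$
\[
 \Pi L'_u\Pi=L_{P_tu},\qquad\Pi R'_u\Pi=R_{P_tu},\qquad u\in\cL(G).
\]

The operator $S=\widetilde L_FR'_F$ is a product of commuting positive operators, so it is positive. Therefore
\[
 2\re\inner{\zeta,SU\zeta}\le\inner{\zeta,S\zeta}+\inner{\zeta,USU\zeta}.
\]
Now $SU=\widetilde L_FU\widetilde R_F$ and $USU=L'_F\widetilde R_F$. Compressing the three operators by $\Pi$ gives the assertion.
\end{proof}

Since $f$ may be unbounded, we apply Lemma \ref{lem:picone} to a truncation that is still a supersolution.

\begin{lemma}\label{lem:trunc}
Let $f$ and $w$ be as in Lemma \ref{lem:two}. For $\delta>0$ put $r=(1+\delta f)^{-1}$ and $F=fr$. There are self-adjoint $Y_t\in\cL(G)$, uniformly bounded for $0<t\le1$, such that
\[
 F-P_tF\ge tY_t\qquad\text{and}\qquad Y_t\to Y\mathrel{:=}w(f)\,rF\ \text{ strongly as }t\downarrow0.
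\]
\end{lemma}
\begin{proof}
The matrix $\left(\begin{smallmatrix}1+\delta f&1\\1&r\end{smallmatrix}\right)$ is positive. Apply $P_t$ to its entries, then multiply by the row $(r,-1)$ on the left and by its adjoint on the right. This gives
\[
 r(1+\delta P_tf)r-2r+P_tr\ge0.
\]
Since $r=r(1+\delta f)r$ and $F=(1-r)/\delta$, it follows that
\[
 F-P_tF\ge r(f-P_tf)r=\int_0^trP_\theta(Af)r\dd\theta\ge\int_0^trP_\theta\big(w(f)f\big)r\dd\theta\mathrel{=:}tY_t.
\]
Let $K=\norm w_\infty$. Then $Af\ge-Kf$, so $e^{-K\theta}P_\theta f$ decreases in $\theta$. For $\theta\le1$ we obtain
\[
 \pm\,rP_\theta\big(w(f)f\big)r\le Ke^K\,rfr\le Ke^K/\delta.
\]
Thus $Y_t$ is uniformly bounded. It converges to $Y$ in $L_2$, and hence strongly.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:two}]
We may assume $\inner{\xi,D\xi}<\infty$. Take $F$, $Y_t$ and $Y$ from Lemma \ref{lem:trunc}. Since $f\ge c$, the operator $F$ is bounded and invertible. Put
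\[
 \zeta=(L_F+R_F)^{-1}\xi,\qquad\xi_1=L_F\zeta,\qquad\xi_2=R_F\zeta,
\]
so that $\xi=\xi_1+\xi_2$. The bounded operators $D_t=(1-e^{-tD})/t$ increase to $D$ as $t\downarrow0$. By Lemmas \ref{lem:picone} and \ref{lem:trunc},
\[
\begin{split}
 2\re\inner{\xi_1,D_t\xi_2}&\ge\frac1t\inner{\zeta,(L_FR_{F-P_tF}+L_{F-P_tF}R_F)\zeta}\\
 &\ge\inner{\zeta,(L_FR_{Y_t}+L_{Y_t}R_F)\zeta}.
\end{split}
\]
Expand $\inner{\xi,D_t\xi}$ and let $t\downarrow0$. Monotone convergence and the normality of $L$ and $R$ give
\begin{equation}\label{eq:split}
 \inner{\xi,D\xi}\ge\inner{\xi_1,D\xi_1}+\inner{\xi_2,D\xi_2}+\inner{\zeta,(L_FR_Y+L_YR_F)\zeta}.
\end{equation}

We now use \eqref{eq:one} with $L_{w(f)}$ for $\xi_1$, and with $R_{w(f)}$ for $\xi_2$. Every operator that remains is a function of $(L_f,R_f)$. Write
\[
 p_1=\frac{a/(1+\delta a)}{a/(1+\delta a)+b/(1+\delta b)},\qquad p_2=1-p_1.
\]
Then \eqref{eq:split} yields
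\[
 \inner{\xi,D\xi}\ge\int\Big[p_1^2w(a)+p_2^2w(b)-\kappa(p_1^2+p_2^2)+p_1p_2\Big(\frac{w(a)}{1+\delta a}+\frac{w(b)}{1+\delta b}\Big)\Big]\dd\nu_\xi.
\]
Here $p_1^2+p_2^2\le1$, and $p_1\to a/(a+b)$ as $\delta\downarrow0$. Moreover,
\[
 p_1^2w(a)+p_2^2w(b)+p_1p_2\big(w(a)+w(b)\big)=p_1w(a)+p_2w(b).
\]
Dominated convergence as $\delta\downarrow0$ now gives \eqref{eq:two}.
\end{proof}

\begin{remark}
Corollary \ref{cor:word} fails for groups with torsion. Let $K$ be a finite group of odd order, and let $T\subset K$ contain exactly one element of each pair $\{k,k^{-1}\}$ with $k\ne e$. Let $G$ be the free product of $K$ with the free group on letters $t_k$, $k\in T$. Take as generators the elements $t_k$ and $t_k^{-1}k$. The Cayley graph consists of copies of the complete graph on $K$, with every edge subdivided, glued at vertices in a tree pattern. Each copy is isometric to the set of one- and two-element subsets of $K$ in the Hamming metric. So the Cayley graph is bipartite and the word length is conditionally negative. However, every nontrivial element of $K$ has length $2$, and the Log--Sobolev constant is at least $\frac12\log\abs K$.

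Torsion can also be harmless in ways that Theorem \ref{thm:lsi} does not detect. For even $n$, the word length on $\mathbb Z_n$ comes from an action on the cube of dimension $n/2$, and this action is free only when $n$ is a power of $2$. Thus Theorem \ref{thm:hyper} does not contain the remaining cases of \cite{Yao1}. We do not know the exact constant for a general action with $\beta>0$.
\end{remark}

\end{document}
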